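\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{definition}
\newtheorem{exm}[subsection]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\sfM}{{\mathsf M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Escape of light from Poisson mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mirror is a compact convex piece of a hyperplane which reflects light on
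both sides. In the Poisson mirror model, independent random mirrors are placed
at the points of a Poisson process, and light is emitted from the origin. For
needles in the plane with rational inclinations, Harris showed that almost
every ray escapes when the needles do not enclose the origin. We prove this
for every distribution of orientations and in every dimension, with a bound on
the escape time. This answers a question of Grimmett, including its case of
uniformly distributed inclinations.
\end{abstract}


\maketitle

\section{Introduction} \label{sec:intro}

Let $\cM$ be a locally finite family of \emph{mirrors} in $\R^d$, $d\ge 2$,
that is, of compact convex sets of dimension $d-1$. Mirrors may cross. Write
$\sfM$ for their union and $V=\R^d\setminus\sfM$ for the vacant set. A ray of
light moves in $V$ at unit speed and is reflected by both sides of each mirror.
It is stopped if it reaches the \emph{singular set} $\Sigma$, which consists of
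the relative boundaries of the mirrors and the intersections of pairs of
mirrors not lying in a common hyperplane. Write $0\lra\infty$ if the origin
belongs to an unbounded component of $V$. This condition is necessary for a
ray from the origin to be unbounded.

Fix $\lambda>0$ and a probability measure $\nu$ on the set of mirrors which
contain the origin and have diameter at most one. In the \emph{Poisson mirror
model}, $\cM=\{x_i+M_i\}$, where the $x_i$ form a Poisson process of intensity
$\lambda$ and the $M_i$ are independent with law $\nu$. The basic case, up to
a change of scale, is that of needles of length $\eps$ in the plane, with
centers of intensity one and inclinations drawn from a measure $\mu$ on
$[0,\pi)$. If $\mu$ is not a point mass, there is a threshold
$\eps_c(\mu)\in(0,\infty)$ such that $\bP(0\lra\infty)$ is positive for
$\eps<\eps_c$ and zero for $\eps>\eps_c$, see \cite{R} and \cite[\S3.3]{G}.
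Harris \cite{H} treated measures $\mu$ carried by the rational multiples of
$\pi$. He proved that for $\eps<\eps_c$, almost surely on the event
$0\lra\infty$, almost every ray from the origin is unbounded. Grimmett
\cite[Question~3.2]{G} asked whether, for general $\mu$, light escapes with
positive probability when $\eps$ is small, whether this persists up to
$\eps_c$, and what happens when $\mu$ is uniform. We answer these three
questions here.

With rational inclinations, a bounded ray takes finitely many directions, and
the theory of rational billiards is available, see \cite{ZK,KMS}. With uniform
inclinations, the reflections in two needles already generate an infinite group
of rotations. The closest earlier result for irrational angles is the recent
theorem \cite{O} that the billiard flow in every irrational triangle is
ergodic. For parallel cubical obstacles, Lutsko and T\'oth \cite{LT} obtained
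an invariance principle in a limit of vanishing density. In the present paper
the density is fixed.

Denote by $x_v(t)$ the position at time $t$ of the ray which leaves the origin
with velocity $v\in\bS^{d-1}$. In what follows, $B_R$ is the closed ball of
radius $R$ about the origin, and $C$ is a constant which depends only on $d$
unless stated otherwise.

\begin{theo}
For each $d\ge2$ there is a constant $c>0$ with the following property. In the
Poisson mirror model with arbitrary $\lambda$ and $\nu$, almost surely on the
event $0\lra\infty$, the ray in almost every direction $v$ is defined for all
time and satisfies
\[
\max_{0\le s\le t}|x_v(s)|\ge(\log\log t)^c
\quad\text{for all large $t$.}
\]
In particular, it is unbounded. If $\nu$ is invariant under rotations, the
same conclusion holds almost surely for each prescribed direction $v$.
\end{theo}

Thus the threshold for the escape of light is the percolation threshold of the
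vacant set, see Corollary~\ref{cor:needles}. Unboundedness alone holds for
every stationary random family of mirrors, see
Proposition~\ref{prop:stationary}. The rate is far below the diffusive rate
considered in \cite[Question~3.4]{G}. We do not settle that question, nor
\cite[Question~3.3]{G}, which concerns a prescribed source among deterministic
mirrors.

The proof takes place on a bundle of orthonormal frames. Let $X$ generate the
motion of a ray, and let $Y$ generate its sideways displacement. These vector
fields commute, and rotation of the frame mixes them. If $u_0$ is the average
of a function $u$ over this rotation, then
\begin{equation}\label{eq:main}
\|Xu_0\|^2+\|Yu_0\|^2\le 4\,\|Xu\|\,\|Yu\|.
\end{equation}
The right side is unchanged when $X$ and $Y$ are replaced by $TX$ and $Y/T$.
For a suitable large $T$, we approximate the indicator function of a set of
long-lived rays by a function $u$ for which both $TXu$ and $Yu/T$ are small.
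By \eqref{eq:main}, the proportion of long-lived directions is then nearly
constant along paths in $V$. It vanishes far away, so it is small near the
source.

The raising and lowering operators used to prove \eqref{eq:main} are those of
Guillemin and Kazhdan \cite{GK}, and were studied on flat surfaces with cone
points by Forni and Moll \cite{FM}. The inequality is a form of the velocity
averaging lemma of Golse, Lions, Perthame, and Sentis \cite{GLPS}, and is
closely related to the commutator formula of Pestov and Uhlmann \cite{PU}. We
do not use the theorem of \cite{O}, but we claim no priority for the
application of angular Fourier analysis to irrational billiards.

The paper is arranged as follows. Section~\ref{sec:unfold} constructs the
frame bundle and estimates the set of rays which pass near $\Sigma$.
Section~\ref{sec:modes} proves \eqref{eq:main}, and Section~\ref{sec:reg}
constructs the function $u$. In Section~\ref{sec:escape}, we obtain an escape
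estimate for any finite family of mirrors and deduce the theorem. Special
cases and examples appear at the end.

\section{Unfolding} \label{sec:unfold}

This section describes reflected motion by smooth vector fields. Until the
Poisson model returns in Section~\ref{sec:escape}, $\cM$ is a fixed family of
$N\ge1$ mirrors, each of diameter at most one.

Near a point of $\sfM\setminus\Sigma$, the set $\sfM$ coincides with a
hyperplane. Cut $\R^d\setminus\Sigma$ open along $\sfM\setminus\Sigma$, so that
each such point is replaced by two points, one for each side. The result is a
manifold with boundary, $\widehat V$. For $x\in\partial\widehat V$, let
$\sigma$ be the reflection in the hyperplane at $x$, with linear part
$\sigma'$. Let $P$ be the quotient of $\widehat V\times O(d)$ by the
identifications
\[
(x,g)\sim(x,\sigma'g),\qquad x\in\partial\widehat V.
\]
The projection $\varpi:P\to\R^d\setminus\Sigma$ is proper.

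The space $P$ is a smooth manifold without boundary. One chart is
$V\times O(d)$. Given a small open ball $B$ about a point of
$\sfM\setminus\Sigma$ and a choice of side, we obtain another chart
$B\times O(d)\to P$. It sends $(x,g)$ to itself if $x$ is on the chosen side,
and to $(\sigma x,\sigma'g)$ otherwise. The transition maps are given by
Euclidean isometries acting on the left. Consequently, the following objects
are well defined on $P$: the measure $dx\,dg$, where $dg$ is the Haar
probability measure; the right action of $O(d)$; and the vector fields
\[
X_i=(ge_i)\cdot\nabla_x,\qquad 1\le i\le d,
\]
where $e_1,\dots,e_d$ is the standard basis. These fields commute and preserve
the measure. We write $|E|$ for the measure of $E\subset P$, and
$\|\cdot\|$ for $L^2$ norms.

Put $X=X_1$ and $Y=X_2$, with local flows $\phi_t$ and $\psi_t$. For $x\in V$,
the curve $\varpi\phi_t(x,g)$ is the ray from $x$ with velocity $ge_1$. The
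projection of an orbit of $X$ or $Y$ has unit speed. Since $\varpi$ is proper,
such an orbit can end in finite time only if its projection converges to a
point of $\Sigma$.

The set $\Sigma$ is a union of at most $N^2$ pieces. Each is the relative
boundary of a mirror, or a convex set of dimension at most $d-2$ and diameter
at most one. For $0<r\le2$, each piece can be covered by $Cr^{2-d}$ balls of
radius $r$. Hence
\begin{equation}\label{eq:tube}
\bigl|\{p\in P\mid\dist(\varpi p,\Sigma)\le r\}\bigr|\le CN^2r^2.
\end{equation}
Let $S(a,r)$ be the set of $p\in P$ for which there is a time $t\in[-a,a]$ such
that $\phi_tp$ is defined and $\dist(\varpi\phi_tp,\Sigma)\le r$.

\begin{lem}\label{lem:near}
If $0<r\le1$ and $a\ge r$, then $|S(a,r)|\le CN^2ar$. Almost every orbit of
$X$, and of $Y$, is defined for all time.
\end{lem}
\begin{proof}
Let $Z$ be the set in \eqref{eq:tube} with $2r$ in place of $r$. The orbit of a
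point of $S(a,r)\setminus Z$ spends time at least $r$ in $Z$ during $[-a,a]$.
Each $\phi_t$ preserves measure on its domain, so Fubini's theorem gives
$r\,|S(a,r)\setminus Z|\le2a|Z|$. The estimate follows from \eqref{eq:tube}.
A point whose orbit ends during $[-a,a]$ lies in $S(a,r)$ for every $r>0$, so
these points form a null set. The same argument applies to $Y$.
\end{proof}

Thus $\phi_t$ and $\psi_t$ are measure preserving flows, defined almost
everywhere. They commute only when the rectangle spanned by the two motions
avoids $\Sigma$, and we now make this precise. For $z=(z_1,z_2)\in\R^2$, let
$p+z$ be the image of $p$ under the time one flow of $z_1X+z_2Y$, when it
exists. The set of such pairs $(p,z)$ is open. Since $X$ and $Y$ commute, the
partial derivatives of $z\mapsto p+z$ are $X$ and $Y$. Therefore, if $p+z$ is
defined for all $z$ in a convex set $Q$, then
\begin{equation}\label{eq:action}
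(p+z)+z'=p+(z+z')\qquad\text{whenever $z,\,z+z'\in Q$.}
\end{equation}
If $p\notin S(a,b)$, then $\psi_s\phi_tp$ exists for $|t|\le a$ and $|s|\le b$,
and its partial derivatives in $t$ and $s$ are again $X$ and $Y$. So in this
case
\begin{equation}\label{eq:rect}
p+(t,s)=\psi_s\phi_tp=\phi_t\psi_sp\qquad(|t|\le a,\ |s|\le b).
\end{equation}

\begin{definition}\label{def:rho}
For $T\ge1$, put $|z|_T=\max(|z_1|/T,\,T|z_2|)$. Let $\rho_T(p)$ be the
supremum of the numbers $r\le1$ such that $p+z$ is defined whenever
$|z|_T\le r$.
\end{definition}

\begin{lem}\label{lem:rho}
The function $\rho_T$ is positive and Borel. For each $p$ and all sufficiently
small $z$, we have $|\rho_T(p+z)-\rho_T(p)|\le|z|_T$. Moreover,
\[
|\{\rho_T<r\}|\le CN^2r^2\qquad(0<r\le1),
\]
with a constant independent of $T$.
\end{lem}
\begin{proof}
The domain of $(p,z)\mapsto p+z$ is open, so $\rho_T$ is positive and lower
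semicontinuous. By \eqref{eq:action}, $\rho_T(p+z)\ge\rho_T(p)-|z|_T$ for small
$z$, and the roles of $p$ and $p+z$ may be exchanged. By \eqref{eq:rect},
$\{\rho_T<r\}\subset S(rT,r/T)$. Apply Lemma~\ref{lem:near}.
\end{proof}

We will remove singularities with the usual logarithmic cutoff. For an integer
$k\ge2$, let $\ell_k(r)$ equal $0$ for $r\le k^{-2}$, equal $1$ for
$r\ge k^{-1}$, and equal $\log(k^2r)/\log k$ in between. Let $h$ be either
$\rho_T$ or $\dist(\varpi(\cdot),\Sigma)$. By Lemma~\ref{lem:rho} and
\eqref{eq:tube}, the integral of $h^{-2}$ over $\{r/2\le h<r\}$ is at most
$CN^2$ for $r\le1$. Summing over dyadic values of $r$ gives
\begin{equation}\label{eq:cutoff}
\int_{\{k^{-2}\le h\le k^{-1}\}}\frac{1}{(h\log k)^2}\le\frac{CN^2}{\log k}.
\end{equation}

\section{Angular modes} \label{sec:modes}

Here we decompose functions on $P$ under rotation of the first two vectors of
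the frame, and prove \eqref{eq:main}. Let $\cD$ be the space of bounded
measurable complex functions $u$ on $P$ which vanish where $|\varpi p|$ is
large, and whose distributional derivatives $Xu$ and $Yu$ lie in $L^2(P)$.

\begin{lem}\label{lem:real}
If $u\in\cD$, then $\langle Xu,Yu\rangle$ is real.
\end{lem}
\begin{proof}
If $u$ is smooth with compact support, integration by parts gives
\[
\langle Xu,Yu\rangle=-\langle u,XYu\rangle=-\langle u,YXu\rangle
=\langle Yu,Xu\rangle.
\]
By Friedrichs' lemma on mollifiers, any compactly supported $u\in\cD$ is a
limit of such functions in the norm $\|u\|+\|Xu\|+\|Yu\|$. For general
$u\in\cD$, put $h=\dist(\varpi(\cdot),\Sigma)$. The functions $\ell_k(h)u$ have
compact support. Since $u$ is bounded and $|Xh|,|Yh|\le1$, they converge to $u$
in the same norm by \eqref{eq:cutoff} and dominated convergence.
\end{proof}

Let $r_\theta\in O(d)$ rotate the plane of $e_1,e_2$ through the angle $\theta$
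and fix its orthogonal complement. Define unitary operators by
$U_\theta u(x,g)=u(x,gr_\theta)$, and let
\[
u_n=\frac1{2\pi}\int_0^{2\pi}e^{-in\theta}\,U_\theta u\,d\theta.
\]
The functions $u_n$ are mutually orthogonal, with sum $u$. Put
$D_\pm=X\mp iY$. From
\[
U_\theta X=(\cos\theta\,X+\sin\theta\,Y)U_\theta,\qquad
U_\theta Y=(-\sin\theta\,X+\cos\theta\,Y)U_\theta,
\]
we get $U_\theta D_\pm=e^{\pm i\theta}D_\pm U_\theta$. Hence, for $u\in\cD$,
each $u_n$ belongs to $\cD$, and
\begin{equation}\label{eq:shift}
(D_+u)_n=D_+u_{n-1},\qquad(D_-u)_n=D_-u_{n+1}.
\end{equation}

\begin{prop}\label{prop:avg}
The inequality \eqref{eq:main} holds for every $u\in\cD$.
\end{prop}
\begin{proof}
Put $\cE_n=\|Xu_n\|^2+\|Yu_n\|^2$. By Lemma~\ref{lem:real},
$\cE_n=\|D_+u_n\|^2=\|D_-u_n\|^2$. In particular,
$\sum_n\cE_n=\|D_+u\|^2$ is finite, so $\cE_n\to0$. By \eqref{eq:shift},
\[
\begin{aligned}
\cE_{n-1}-\cE_{n+1}
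&=\|(Xu)_n-i(Yu)_n\|^2-\|(Xu)_n+i(Yu)_n\|^2\\
&\le4\,\|(Xu)_n\|\,\|(Yu)_n\|.
\end{aligned}
\]
Sum over $n=1,3,5,\dots$. The left side telescopes to $\cE_0$. The right side
is at most $4\|Xu\|\|Yu\|$ by the Cauchy--Schwarz inequality.
\end{proof}

For $d\ge3$, the function $u_0$ is an average over only one great circle of
directions. The next result passes to the whole sphere. Call a function $f$ on
$P$ a \emph{ray function} if, for $x\in V$, the value $f(x,g)$ depends only on
$x$ and $ge_1$. Write $\bar f(x)=\int f(x,g)\,dg$.

\begin{prop}\label{prop:div}
Let $f\in L^2(P)$ be a ray function, let $u\in\cD$, and let $\xi$ be a smooth
real vector field with compact support in $V$. Then
\[
\Bigl|\int_V\bar f\,\dv\xi\Bigr|
\le C\Bigl(\sqrt{\|Xu\|\,\|Yu\|}+\|Xu\|\Bigr)\|\xi\|
+C\,\|f-u\|\,\|\nabla\xi\|.
\]
\end{prop}
\begin{proof}
Put $\xi_i(x,g)=\xi(x)\cdot ge_i$, so that $\dv\xi=\sum_iX_i\xi_i$. For
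$i\ge2$, right multiplication by the matrix which exchanges $e_2$ and $e_i$
preserves $f$. Thus $\langle f,X_i\xi_i\rangle=\langle f,Y\xi_2\rangle$, and
\[
\int_V\bar f\,\dv\xi
=(d-1)\langle f,X\xi_1+Y\xi_2\rangle-(d-2)\langle f,X\xi_1\rangle.
\]
Replacing $f$ by $u$ on the right causes an error of at most
$C\|f-u\|\|\nabla\xi\|$. We have
$|\langle u,X\xi_1\rangle|\le\|Xu\|\|\xi\|$. The function $X\xi_1+Y\xi_2$ is
the trace of the bilinear form $\nabla\xi$ on the plane spanned by $ge_1$ and
$ge_2$, so it is fixed by every $U_\theta$. Therefore
\[
\langle u,X\xi_1+Y\xi_2\rangle=\langle u_0,X\xi_1+Y\xi_2\rangle
=-\langle Xu_0,\xi_1\rangle-\langle Yu_0,\xi_2\rangle,
\]
and Proposition~\ref{prop:avg} completes the proof.
\end{proof}

\section{Regularization} \label{sec:reg}

We now produce the functions $f$ and $u$ to which Proposition~\ref{prop:div}
will be applied. Let $E(R,t)$ be the set of $p\in P$ whose $X$-orbit is defined
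for all time and satisfies $\varpi\phi_sp\in B_R$ for $0\le s\le t$. This is a
Borel set, and its indicator is a ray function. Fix $R\ge1$ and an integer
$k\ge2$, and put
\[
A=NR^{d/2},\qquad t_k=k^{4(k^6+1)}.
\]
The first step is to find a time scale at which few rays escape.

\begin{lem}\label{lem:scale}
There are numbers $T\in[1,t_k]$ and $R'\in[R,R+1]$ such that the indicator $f$
of $E(R',T)$ satisfies
\[
\|f\circ\phi_t-f\|\le CAk^{-3},\qquad\|f\circ\psi_s-f\|\le CAk^{-3}
\]
for $0\le t\le a$ and $0\le s\le b$, where $a=T/(2k^2)$ and $b=1/(2k^2T)$.
\end{lem}
\begin{proof}
For $0\le j\le k^6$, put
\[
T_j=k^{4(j+1)},\qquad R_j=R+1-jk^{-6},\qquad E_j=E(R_j,T_j).
\]
The sets $E_j$ decrease, and $|E_0|\le CR^d$. So there is an index $j<k^6$ with
$|E_j\setminus E_{j+1}|\le CR^dk^{-6}$. Take $T=T_{j+1}$, $R'=R_{j+1}$, and
$E=E_{j+1}$.

Since $a+T_j\le T$, we have $\phi_tE\subset E_j$ for $0\le t\le a$. As $\phi_t$
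preserves measure,
\[
\|f\circ\phi_t-f\|^2=2\,|\phi_tE\setminus E|\le2\,|E_j\setminus E|
\le CA^2k^{-6}.
\]

Next, let $p\in E\setminus S(T_j,b)$ and $0\le s\le b$. By \eqref{eq:rect}, the
ray of $\psi_sp$ remains within distance $b$ of the ray of $p$ until time
$T_j$. Since $b\le k^{-6}$, it remains in $B_{R_j}$. Thus
$\psi_s(E\setminus S(T_j,b))\subset E_j$ up to a null set. We have
$T_jb=k^{-6}/2$, so Lemma~\ref{lem:near} gives
\[
\|f\circ\psi_s-f\|^2=2\,|\psi_sE\setminus E|
\le2\,|E_j\setminus E|+2\,|S(T_j,b)|\le CA^2k^{-6}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:reg}
With $f$ and $T$ as in Lemma~\ref{lem:scale}, there is a function $u\in\cD$
such that
\[
T\|Xu\|+T^{-1}\|Yu\|+\|u-f\|\le\frac{CA}{\sqrt{\log k}}.
\]
\end{prop}
\begin{proof}
Write $\rho=\rho_T$, and let $\Omega=\{\rho>1/(2k^2)\}$. For $p\in\Omega$, the
point $p+z$ is defined for all $z$ in a neighborhood of the rectangle
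$Q=[0,a]\times[0,b]$. Put
\[
F(p)=\frac1{ab}\int_Qf(p+z)\,dz.
\]
Then $0\le F\le1$. By \eqref{eq:action}, for small $z'$ the value $F(p+z')$ is
the average of $f(p+z)$ over $Q+z'$. So $F$ is Lipschitz along the orbits of
$X$ and $Y$ in $\Omega$, with constants $1/a$ and $1/b$. Almost everywhere in
$\Omega$, its derivatives along these orbits are
\[
\begin{aligned}
XF(p)&=\frac1{ab}\int_0^b(f\circ\phi_a-f)(\psi_sp)\,ds,\\
YF(p)&=\frac1{ab}\int_0^a(f\circ\psi_b-f)(\phi_tp)\,dt.
\end{aligned}
\]
Also, $F-f$ is the average of $f\circ\phi_t\circ\psi_s-f$ over $(t,s)\in Q$.
The flows preserve measure, so Minkowski's inequality and
Lemma~\ref{lem:scale} give
\begin{equation}\label{eq:F}
T\|XF\|_{L^2(\Omega)}+T^{-1}\|YF\|_{L^2(\Omega)}+\|F-f\|_{L^2(\Omega)}
\le CA/k.
\end{equation}

Let $\chi=\ell_k(\rho)$, and define $u=\chi F$ on $\Omega$ and $u=0$ elsewhere.
The factor $\chi$ vanishes where $\rho\le k^{-2}$. By Lemma~\ref{lem:rho}, $u$
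is therefore uniformly Lipschitz along all orbits of $X$ and $Y$. By Fubini's
theorem in flow boxes, its derivatives along these orbits are its
distributional derivatives. The function $u$ is bounded, and vanishes where
$|\varpi p|>R+1+a+b$. Hence $u\in\cD$.

Lemma~\ref{lem:rho} gives $|X\rho|\le1/T$ and $|Y\rho|\le T$. So
\eqref{eq:cutoff} yields
\[
T\|X\chi\|+T^{-1}\|Y\chi\|\le CN/\sqrt{\log k}.
\]
Finally, $\|(1-\chi)f\|^2\le|\{\rho<1/k\}|\le CN^2/k^2$. Combine these two
estimates with \eqref{eq:F} and the product rule.
\end{proof}

\section{Escape} \label{sec:escape}

In this section, we bound the measure of the set of rays which have not escaped
by time $t$, first for a finite family and then for the Poisson model. Pairs
$(x,v)\in V\times\bS^{d-1}$ are measured by Lebesgue measure times the uniform
probability measure. For a finite family $\cM$ and $\delta>0$, let
$W_\delta(\cM)$ be the unbounded component of $\{x\mid\dist(x,\sfM)>\delta\}$.

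\begin{thm}\label{thm:finite}
Let $\cM$ be a family of $N\ge1$ mirrors of diameter at most one, and let
$R\ge1$, $0<\delta\le1$, and $t\ge16$. The set of pairs $(x,v)$ with
$x\in W_\delta(\cM)$ whose ray stays in $B_R$ during $[0,t]$ has measure at
most
\[
\frac{CN(R/\delta)^{3d}}{\sqrt{\log\log t}}.
\]
\end{thm}
\begin{proof}
The measure is at most $CR^d$, which suffices if $t<t_2$. Otherwise, let $k$ be
the largest integer with $t_k\le t$. Then $\log\log t\le C\log k$. Take $f$ as
in Lemma~\ref{lem:scale}, and put $W=W_\delta(\cM)\cap B_R$. Since
$E(R,t)\subset E(R',T)$, it is enough to bound $\int_W\bar f$. Note that
$\bar f$ vanishes outside $B_{R+1}$. Propositions~\ref{prop:div}
and~\ref{prop:reg} give
\begin{equation}\label{eq:test}
\Bigl|\int_V\bar f\,\dv\xi\Bigr|
\le\frac{CNR^{d/2}}{\sqrt{\log\log t}}\bigl(\|\xi\|+\|\nabla\xi\|\bigr)
\end{equation}
for every smooth vector field $\xi$ with compact support in $V$.

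Let $y$ be a point at distance less than $\delta/4$ from $W$. There is a path
in $B_{R+2}$ from $y$ to a point $y'$ with $|y'|=R+2$, whose distance from
$\sfM$ exceeds $3\delta/4$. Tile $\R^d$ by closed cubes of diameter $\delta/4$.
Among the cubes which meet the path, choose a chain without repetitions from
$y$ to $y'$, consecutive cubes having a common point. This chain contains a
polygonal path $\gamma$ from $y$ to $y'$ of length
$\Lambda\le CR^d\delta^{1-d}$, whose distance from $\sfM$ exceeds $\delta/2$.
Parametrize $\gamma$ by arc length.

Let $\beta\ge0$ be a smooth function of integral one, supported in the interior
of $B_{\delta/4}$, with $\|\beta\|+\|\nabla\beta\|\le C\delta^{-1-d/2}$. Define
\[
\xi(x)=\int_0^\Lambda\beta(x-\gamma(s))\,\gamma'(s)\,ds.
\]
This vector field has compact support in $V$, and
\[
\dv\xi(x)=\beta(x-y)-\beta(x-y'),\qquad
\|\xi\|+\|\nabla\xi\|\le CR^d\delta^{-3d/2}.
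\]
The term $\beta(x-y')$ is supported where $\bar f=0$. So \eqref{eq:test} gives
\[
\int\bar f(x)\,\beta(x-y)\,dx
\le\frac{CN(R/\delta)^{3d/2}}{\sqrt{\log\log t}}.
\]
Integrate over all $y$ at distance less than $\delta/4$ from $W$. These points
form a set of volume at most $CR^d$, and the integral of the left side is at
least $\int_W\bar f$.
\end{proof}

To apply this result to the Poisson model, we must control the width of the
passages between the mirrors. For a positive integer $R$, let $\cM_R$ be the
family of mirrors of the model which meet $B_R$, and put $\delta_R=R^{-d-2}$.

\begin{lem}\label{lem:gaps}
Almost surely, the following hold for all large integers $R$.
\begin{enumerate}
\item The family $\cM_R$ has at most $R^{d+2}$ members.
\item If $x$ lies in the unbounded component of the vacant set of $\cM_R$, at
distance greater than $\delta_R$ from the mirrors, then
$x\in W_{\delta_R}(\cM_R)$.
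\end{enumerate}
\end{lem}
\begin{proof}
In this proof, $C$ may also depend on $\lambda$. The expected size of $\cM_R$
is at most $CR^d$. So (1) follows from Markov's inequality and the
Borel--Cantelli lemma.

Write $\delta=\delta_R$. Call a subfamily of $\cM_R$ a \emph{near miss} if its
members have no common point, but their closed $\delta$-neighborhoods do. Fix
shapes $M_0,\dots,M_q$, where $1\le q\le d$. The translates $x_i+M_i$ have a
common point precisely when $(x_1-x_0,\dots,x_q-x_0)$ belongs to
\[
K=\{(y_0-y_1,\dots,y_0-y_q)\mid y_i\in M_i\}\subset\R^{dq}.
\]
This is a compact convex set of diameter at most $C$. If the
$\delta$-neighborhoods have a common point, the same vector lies within
$2\sqrt q\,\delta$ of $K$. By Steiner's formula, the vectors which give a near
miss form a set of volume at most $C\delta$. By the multivariate Mecke formula
\cite[Thm.~4.4]{LP}, the expected number of near misses with at most $d+1$
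members is at most $CR^d\delta=CR^{-2}$. So, almost surely, there are none for
large $R$. By Helly's theorem, there are then no near misses of any size.

Let $\sfM_R$ be the union of the members of $\cM_R$, and $\sfM_R^\delta$ the
union of their closed $\delta$-neighborhoods. We have shown that these two
finite families of compact convex sets have the same nerve. Induction on the
number of sets, using the Mayer--Vietoris sequence, shows that the inclusion
$\sfM_R\subset\sfM_R^\delta$ induces an isomorphism in \v{C}ech cohomology. For
compact $L\subset\R^d$, Alexander duality gives an isomorphism
$\widetilde H_0(\R^d\setminus L)\simeq\check H^{d-1}(L)$, natural with respect
to inclusions \cite[Ch.~6, \S2]{Sp}. Hence the inclusion
$\R^d\setminus\sfM_R^\delta\subset\R^d\setminus\sfM_R$ induces a bijection on
components. The two unbounded components correspond, which proves (2).
\end{proof}

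We can now establish the result announced in the introduction.

\begin{thm}\label{thm:poisson}
Let $\kappa=6d^2+20d+8$ and $c=1/(\kappa+1)$. In the Poisson mirror model,
almost surely on the event $0\lra\infty$, for almost every $v$ the ray $x_v$ is
defined for all time, and $\max_{s\le t}|x_v(s)|\ge(\log\log t)^c$ for all
large $t$. If $\nu$ is invariant under rotations, this holds almost surely for
each prescribed $v$.
\end{thm}
\begin{proof}
Fix a nonempty configuration which satisfies the conclusions of
Lemma~\ref{lem:gaps}. While a ray remains in $B_R$, it is a ray of the finite
family $\cM_R$. So almost every ray is defined for all time, by
Lemma~\ref{lem:near}.

Let $L$ be a compact subset of an unbounded component of $V$. For large $R$, we
have $L\subset W_{\delta_R}(\cM_R)$. By Theorem~\ref{thm:finite}, the pairs
$(x,v)\in L\times\bS^{d-1}$ whose ray stays in $B_R$ until time
$\exp\exp R^\kappa$ form a set of measure at most
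\[
CR^{d+2}\,R^{3d(d+3)}\,R^{-\kappa/2}=CR^{-2}.
\]
By the Borel--Cantelli lemma, almost every ray starting in $L$ leaves $B_R$ by
time $\exp\exp R^\kappa$ for all large integers $R$. Take $R$ to be the integer
part of $(\log\log t)^{1/\kappa}$. For all large $t$, such a ray reaches
distance $(\log\log t)^c$ from its starting point by time $t$.

Call $(x,v)$ \emph{slow} if $x$ lies in an unbounded component of $V$ and its
ray is stopped or fails this last property. The unbounded components are
covered by countably many compact sets $L$, so the slow pairs almost surely
form a null set. By Fubini's theorem, the probability that $(x,v)$ is slow
vanishes for almost every $(x,v)$. By stationarity, this probability does not
depend on $x$. So it vanishes at $x=0$ for almost every $v$, and a second use
of Fubini's theorem gives the first assertion. If $\nu$ is invariant under
rotations, the probability does not depend on $v$ either.
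\end{proof}

The remainder of the paper treats some particular models.

\subsection{Stationary mirrors}
If no rate is required, independence plays no role. Let $\cM$ be a locally
finite family of mirrors of arbitrary diameters. Call $(x,v)$
\emph{exceptional} if there is a finite subfamily for which $x$ lies in the
unbounded vacant component, while the ray of $(x,v)$ in that subfamily is
bounded or is stopped. Apply Lemma~\ref{lem:near} and
Theorem~\ref{thm:finite} to each finite subfamily, after a change of scale. Let
$t\to\infty$, and then let $R\to\infty$ and $\delta\to0$. There are countably
many finite subfamilies, so the exceptional pairs form a null set.

Suppose that $x$ lies in an unbounded component of $V$, and that the ray of
$(x,v)$ is bounded or is stopped. Then $(x,v)$ is exceptional, as one sees from
the subfamily of mirrors which meet a ball containing the ray. The last
paragraph of the proof of Theorem~\ref{thm:poisson}, with exceptional pairs in
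place of slow ones, now gives the following.

\begin{prop}\label{prop:stationary}
Let $\cM$ be a random locally finite family of mirrors whose law is invariant
under translations. For almost every $v$, the pair $(0,v)$ is almost surely not
exceptional. In particular, $x_v$ is almost surely unbounded on the event
$0\lra\infty$. If the law is also invariant under rotations, these statements
hold for every $v$.
\end{prop}

The facets of a convex polytope are mirrors. So this applies to stationary
wind-tree models with polyhedral trees of arbitrary orientations, overlapping
or not.

\subsection{Needles}
Return to needles of length $\eps$ in the plane, with inclinations of law
$\mu$. Let $\theta_\mu(\eps,v)$ be the probability that the ray from the origin
with velocity $v$ is unbounded, and let $\theta_\mu(\eps)$ be its average over
$v$. The next result answers the three parts of \cite[Question~3.2]{G}.

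\begin{cor}\label{cor:needles}
For every $\mu$ and every $\eps>0$, the equality
\[
\theta_\mu(\eps,v)=\bP(0\lra\infty)
\]
holds for almost every $v$. If $\mu$ is absolutely continuous, and in
particular if $\mu$ is uniform, it holds for every $v$. Consequently, if $\mu$
is not a point mass, then $\theta_\mu(\eps)>0$ for $\eps<\eps_c(\mu)$ and
$\theta_\mu(\eps)=0$ for $\eps>\eps_c(\mu)$.
\end{cor}
\begin{proof}
A ray stays in the closure of its vacant component, so
$\theta_\mu(\eps,v)\le\bP(0\lra\infty)$. Proposition~\ref{prop:stationary}
gives equality for almost every $v$, and the last assertion follows.

Now fix $v$, and let $\mu$ be absolutely continuous. The event that $(0,v)$ is
exceptional is a countable union of events, each determined by the needles with
centers in some ball. For uniform inclinations, these events have probability
zero by Proposition~\ref{prop:stationary}. The law of the needles with centers
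in a given ball under $\mu$ is absolutely continuous with respect to their law
under the uniform measure. So the events have probability zero under $\mu$ as
well.
\end{proof}

\subsection{Further examples}
Two examples show that the restrictions on directions and on the shape of the
mirrors cannot simply be dropped.

\begin{exm}
Suppose that $\mu$ has an atom at the horizontal inclination, and that
$\bP(0\lra\infty)>0$. Deleting needles preserves the event $0\lra\infty$, and
the needles which meet $B_{2\eps}$ are independent of the others. So the
following event has positive probability: $0\lra\infty$, and the only needles
which meet $B_{2\eps}$ are two horizontal needles inside $B_\eps$, crossing the
vertical axis above and below the origin. On this event, the vertical ray is
periodic. Thus $\theta_\mu(\eps,v)<\bP(0\lra\infty)$ for vertical $v$.
\end{exm}

\begin{exm}
Take as reflectors two short arcs of a noncircular ellipse, centered at the
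ends of its minor axis. Their complement is connected. A ray close to the minor
axis stays between the branches of a confocal hyperbola, and is reflected back
and forth between the two arcs forever. These rays form a set of positive
measure, so Theorem~\ref{thm:finite} fails for curved mirrors.
\end{exm}

\end{document}
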